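# On the syzygies of adjoint bundles and of covers of projective space

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $L$ be an ample, base-point-free line bundle on a projective variety $X$. Recall that $L$ satisfies property $N_p$ if it embeds $X$ with $\operatorname{Sym}H^0(L)\to\bigoplus_t H^0(L^{\otimes t})$ surjective, and the first $p$ steps of the minimal resolution of this ring are linear. Thus $N_1$ asks that the ideal of $X$ be generated by quadrics, $N_2$ asks also that the relations among them be generated by linear ones, and so on. This paper is concerned with how much positivity is needed to guarantee $N_p$. The known general theorems require one more copy of an ample bundle for each step of the resolution. We show that one copy for every two steps is enough, and that for powers of a base-point-free bundle this is optimal.

Green [G] proved that a line bundle of degree at least $2g+1+p$ on a curve of genus $g$ satisfies $N_p$. In dimension $n$ the basic result is due to Ein and Lazarsfeld [EL]: if $X$ is smooth, $A$ is very ample and $B$ is nef, then $K_X\otimes A^{\otimes m}\otimes B$ satisfies $N_p$ for $m\ge n+1+p$. Bangere and Lacini [BL] obtained the same bound for $A$ ample and base-point-free and $B$ trivial. The analogous statement for merely ample $A$, Mukai's conjecture, has been disproved by Caucci and Park [CP]. For the powers $A^{\otimes l}$ of a base-point-free bundle there are bounds in terms of Castelnuovo–Mumford regularity, due to Gallego and Purnaprajna [GP1] and to Hering, Schenck and Smith [HSS].

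In all these higher dimensional bounds $p$ appears with coefficient $1$. The same is true for $\mathcal O_{\mathbf P^n}(d)$, which satisfies $N_{d+1}$ by work of Bruns, Conca and Römer [BCR], whereas Ottaviani and Paoletti [OP] conjectured $N_{3d-3}$. We prove the following for every $p\ge 1$ (Theorems 3.1 and 4.1).

(1) *If $X$ is smooth of dimension $n$, $A$ is very ample and $B$ is nef, then $K_X\otimes A^{\otimes m}\otimes B$ satisfies $N_p$ for $m\ge n+1+p/2$.*

(2) *If $X$ is Cohen–Macaulay, $A$ is ample and base-point-free and $\mathcal O_X$ is $r$-regular with respect to $A$, then $A^{\otimes l}$ satisfies $N_p$ for $l\ge r+p/2$.*

The bound in (2) is sharp for every even $p$, every $r\ge2$ and every dimension. In (1) we do not determine the best coefficient of $p$; for $n\ge 2$ it lies between $1/3$ and $1/2$.

Both results follow from a theorem on finite covers $X\to\mathbf P^n$, proved in Section 2. Direct images under a finite morphism are used to study multiplication maps in [GP2], and a finite map to $\mathbf P^n$ is used to study syzygies in [BL]. Here the direct image reduces the problem to a statement about tensor powers of the syzygy bundle of $\mathcal O_{\mathbf P^n}(k)$ (Proposition 2.2). The relevant cohomology group is not zero in our range. We analyze it by restricting to lines, and show that it maps to zero in the group which governs $N_p$.

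Section 3 treats adjoint bundles. Section 4 treats powers of a line bundle, with consequences for Calabi–Yau, canonically polarized and toric varieties. Section 5 contains the examples on sharpness.

**Convention.** We work over $\mathbf C$. A vector space is *built from* certain others if it has a finite filtration whose quotients are subquotients of them.

## 1. Preliminaries

Let $U$ be a vector space of dimension $n+1$, let $\mathbf P=\mathbf P^n$ be the space of its one-dimensional quotients, and put $S_j=S^jU$. For a globally generated bundle $\mathcal E$ we write $M_{\mathcal E}$ for the kernel of $H^0(\mathcal E)\otimes\mathcal O\to\mathcal E$. On $\mathbf P$ we put $M_k=M_{\mathcal O(k)}$ and $\mathcal R=M_1=\Omega^1_{\mathbf P}(1)$. The Schur functor of a partition $\mu$ is $\mathbb S_\mu$.

**1.1.** An $r$-regular sheaf on a projective space has a resolution whose $j$-th term is a sum of copies of $\mathcal O(-r-j)$. The tensor product of an $r$-regular and an $r'$-regular vector bundle is $(r+r')$-regular (see [L], §1.8). The bundles $\wedge^j\mathcal R$ are $1$-regular. If $\mathcal E$ is a $0$-regular bundle, it is globally generated and $M_{\mathcal E}$ is $1$-regular.

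**1.2.** An ample, base-point-free line bundle $L$ satisfies $N_p$ if $H^1(\wedge^qM_L\otimes L^{\otimes t})=0$ for $1\le q\le p+1$ and $t\ge1$ (see [EL], §1).

For $v\in H^0(L)$, the multiplication $v:\wedge^qM_L\to\wedge^qM_L\otimes L$ factors through the inclusion $\wedge^qM_L\subset\wedge^qH^0(L)\otimes\mathcal O$. Indeed, it is the restriction of $\omega\mapsto\partial(v\wedge\omega)$, where $\partial$ is the Koszul differential.

**1.3.** Let $G$ be the Grassmannian of lines in $\mathbf P$, with tautological sequence $0\to\mathcal S\to U\otimes\mathcal O_G\to\mathcal Q\to0$, where $\mathcal Q$ has rank $2$. We need these consequences of Bott's theorem [Bo].

(a) The bundle $\mathbb S_\mu\mathcal R(j)$ is globally generated if $j\ge\mu_1$, and has no sections otherwise. If $H^i(\mathbb S_\mu\mathcal R(j))\ne0$ with $i\ge1$, then $\mu_i\ge j+i+1$.

(b) If $H^t(G,\mathbb S_\alpha\mathcal Q\otimes\mathbb S_\gamma\mathcal S)\neq0$ with $t\ge1$, then $\gamma_s\ge\alpha_2+s+1$ for some $s\ge t/2$. If $\alpha_2\ge\gamma_1$, the bundle is globally generated, and its sections form the irreducible representation $\mathbb S_{(\alpha,\gamma)}U$.

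(c) Consequently, if a $GL(U)$-stable space of sections generates a direct sum of bundles $\mathbb S_\alpha\mathcal Q\otimes\mathbb S_\gamma\mathcal S$, it is the space of all sections.

**1.4.** We recall the construction used in the proof of the Grauert–Mülich theorem (see [OSS]). Let $\mathbf F$ be the variety of pairs consisting of a line and a point on it, with projections $\pi:\mathbf F\to\mathbf P$ and $\rho:\mathbf F\to G$. Put $\Lambda=\rho^*\det\mathcal Q\otimes\pi^*\mathcal O(-1)$. Then
$$0\to\rho^*\mathcal S\to\pi^*\mathcal R\to\Lambda\to0$$
is exact, and $\Omega^1_\pi=\rho^*\mathcal S\otimes\Lambda^{-1}$.

Let $\mathcal V$ be a direct summand of a sum of tensor products of bundles $M_k$. The Harder–Narasimhan filtrations of its restrictions to lines give an increasing filtration $\Phi^a$ of $\pi^*\mathcal V$, with
$$\Phi^a/\Phi^{a-1}=\rho^*\mathcal V_{[a]}\otimes\Lambda^{a}$$
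for certain bundles $\mathcal V_{[a]}$ on $G$. This is functorial and compatible with tensor products. For $M_k$ the only nonzero pieces are
$$(M_k)_{[0]}=\ker(S_k\otimes\mathcal O_G\to S^k\mathcal Q),\qquad (M_k)_{[1]}=S^{k-1}\mathcal Q .$$

By the Leibniz rule, differentiation along the fibers of $\pi$ maps $\Phi^a$ to $\Phi^{a+1}\otimes\Omega^1_\pi$. The graded pieces of the relative de Rham complex therefore give $\mathcal O_G$-linear complexes, starting in degree $0$,
$$\mathcal C_a(\mathcal V):\quad \mathcal V_{[a]}\to\mathcal V_{[a+1]}\otimes\mathcal S\to\mathcal V_{[a+2]}\otimes\wedge^2\mathcal S\to\cdots\qquad(a\in\mathbf Z).$$

For $\mathcal V=\mathbb S_\mu\mathcal R$, the fibers of these complexes compute the cohomology of the abelian Lie algebra $\operatorname{Hom}(\mathcal S,\Lambda)$ with values in $\mathbb S_\mu(\Lambda\oplus\mathcal S)$. By Kostant's theorem [K], the $e$-th cohomology sheaf of $\mathcal C_a(\mathbb S_\mu\mathcal R)$ vanishes unless $\mu_{e+1}=a+e$. In that case it is
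$$\mathbb S_\gamma\mathcal S,\qquad \gamma=(\mu_1+1,\dots,\mu_e+1,\mu_{e+2},\mu_{e+3},\dots),\qquad|\gamma|=|\mu|-a. \tag{1.4.1}$$

**1.5.** Suppose that $\mathcal V_{[a']}=0$ for all $a'>a$. The quotient map $\pi^*\mathcal V\to\rho^*\mathcal V_{[a]}\otimes\Lambda^a$, followed by $\rho_*$ or $R^1\rho_*$, gives maps
$$\sigma:H^0(\mathcal V(a))\to H^0\big(G,(\det\mathcal Q)^{a}\otimes\mathcal V_{[a]}\big),$$
$$\sigma:H^1(\mathcal V(j))\to H^0\big(G,\mathbb S_{(a-1,\,j+1)}\mathcal Q\otimes\mathcal V_{[a]}\big)\qquad(0\le j\le a-2).$$
We call them *symbols*. They are functorial and compatible with products. They are isomorphisms when $\mathcal V=\mathbb S_\mu\mathcal R$ and $\mu_1=a$, because then $\mathcal V=R\pi_*(\rho^*\mathcal V_{[a]}\otimes\Lambda^a)$, by Bott's theorem on the fibers of $\pi$.

## 2. Covers of projective space

The aim of this section is to prove the following criterion.

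**Theorem 2.1.** *Let $f:X\to\mathbf P$ be a finite flat morphism from a projective variety. Let $L_0$ be a line bundle on $X$, and let $\mathcal N$ be the kernel of $f^*f_*L_0\to L_0$. Assume that*
$$f_*(\mathcal N^{\otimes b}\otimes L_0^{\otimes t})\ \text{ is $b$-regular for all } b\ge0,\ t\ge1. \tag{$*$}$$
*Then $L=L_0\otimes f^*\mathcal O(k)$ satisfies $N_{2k}$ for every $k\ge1$.*

Condition $(*)$ disposes of all the cohomology groups arising from 1.2 but one. The remaining group is handled by a result which involves only projective space.

**Proposition 2.2.** *If $k\ge1$ and $1\le q\le2k+1$, the multiplication map*
$$S_k\otimes H^1(M_k^{\otimes q})\to H^1(M_k^{\otimes q}(k))$$
*is surjective.*

The proof needs four lemmas. The first one provides generators for the cohomology.

**Lemma 2.3.** *Let $\mathcal E_0$ be a $0$-regular bundle on $\mathbf P$, let $W_0=H^0(\mathcal E_0)$, and let $\mathcal E=\mathcal E_0(k)$ with $k\ge1$. If $q\le2k+3$, the natural maps*
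$$\mathcal R\otimes S_{k-1}\otimes W_0\to M_k\otimes W_0\to M_{\mathcal E},\qquad W_0\otimes\mathcal O(k)\to\mathcal E$$
*induce a surjection*
$$H^1\big((\mathcal R\otimes S_{k-1}\otimes W_0)^{\otimes q}\otimes W_0\otimes\mathcal O(k)\big)\to H^1(M_{\mathcal E}^{\otimes q}\otimes\mathcal E).$$

*Proof.* The bundle $M_{\mathcal E}(1)$ is globally generated, and $H^0(M_{\mathcal E}(1))=H^0(\mathcal R\otimes\mathcal E)$. This space is a quotient of $\wedge^2U\otimes H^0(\mathcal E(-1))$, because $H^1(\wedge^2\mathcal R\otimes\mathcal E(-1))=0$ by 1.1. Also $S_{k-1}\otimes W_0\to H^0(\mathcal E(-1))$ is onto. Hence $\mathcal R\otimes S_{k-1}\otimes W_0\to M_{\mathcal E}$ is onto.

Its kernel $\mathcal K$ is $1$-regular, for the following reasons.

- $H^1(\mathcal K)=0$, since $H^0(M_{\mathcal E})=H^1(\mathcal R)=0$.
- $H^2(\mathcal K(-1))$ is the cokernel of $S_{k-1}\otimes W_0\to H^1(M_{\mathcal E}(-1))=H^0(\mathcal E(-1))$, so it is zero.
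- For $i\ge3$, $H^i(\mathcal K(1-i))$ is a quotient of $H^{i-2}(\mathcal E(1-i))=0$.

So $M_{\mathcal E}$ has a resolution with $\mathcal R\otimes S_{k-1}\otimes W_0$ in degree $0$ and copies of $\mathcal O(-l)$ in each degree $l\ge1$. Tensor $q$ copies of it with the linear resolution of $\mathcal E$ which begins with $W_0\otimes\mathcal O(k)$. We obtain a resolution of $M_{\mathcal E}^{\otimes q}\otimes\mathcal E$ whose $l$-th term is a sum of bundles $\mathbb S_\mu\mathcal R(k-l)$ with $|\mu|\le q$.

If such a bundle had $H^{l+1}\ne0$ with $l\ge1$, then 1.3(a) would give $\mu_{l+1}\ge k+2$, so $|\mu|\ge2k+4$. This is impossible, and the lemma follows. $\square$

From here until the end of (2.7) we assume $n\ge2$. We fix $k\ge1$ and a finite dimensional vector space $W$, and put $M=M_k\otimes W$.

For $1\le h\le k$ and a vector space $E$, define
$$J_h(E)=\sum_{g\in S^{k-h}E}S^{2h}\big(g\cdot S^{h-1}E\otimes W\big)\ \subset\ S^{2h}(S^{k-1}E\otimes W).$$
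This is a polynomial functor of $E$. Each element of $J_h(U)$ defines a map $S^{2h}\mathcal R\to S^{2h}M$, through
$$S^{2h}\mathcal R\otimes S^{2h}(S_{k-1}\otimes W)\subset S^{2h}(\mathcal R\otimes S_{k-1}\otimes W)\to S^{2h}M.$$
The second lemma says that these maps produce classes divisible by forms of degree $k$.

**Lemma 2.4.** *The image of $J_h(U)\otimes H^1(S^{2h}\mathcal R(h-1))$ in $H^1(S^{2h}M(h-1))$ is contained in $S_k\cdot H^1(S^{2h}M(h-1-k))$.*

*Proof.* The exact sequence $0\to S^{2h}\mathcal R\to S_{2h}\otimes\mathcal O\to S_{2h-1}\otimes\mathcal O(1)\to0$ shows that
$$H^1(S^{2h}\mathcal R(h-1))=S_h\cdot H^1(S^{2h}\mathcal R(-1)).$$

Let $0\ne g\in S_{k-h}$. The map defined by an element of $S^{2h}(gS_{h-1}\otimes W)$ factors through the map $S^{2h}(M_h\otimes W)\to S^{2h}M$ induced by $g:M_h\to M_k$. So it is enough to show that the latter sends $H^1(S^{2h}(M_h\otimes W)(-1))$ into $g\cdot H^1(S^{2h}M(h-1-k))$.

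For $j=h,k$, define a vector bundle $\mathcal D_j$ by
$$0\to S^{2h}(M_j\otimes W)\to S^{2h}(S_j\otimes W)\otimes\mathcal O\to\mathcal D_j\to0 .$$
On the scheme $g=0$ the subspace $gS_h\subset S_k$ lies in $M_k$. Hence the map $\mathcal D_h\to\mathcal D_k$ induced by $g$ vanishes on that scheme, and it equals $g$ times a map $\mathcal D_h\to\mathcal D_k(h-k)$. Every class in $H^1(S^{2h}(M_h\otimes W)(-1))$ is the coboundary of a section of $\mathcal D_h(-1)$, so the claim follows. $\square$

We will show that multiples of these classes span $H^1(S^qM(k))$. To do so we must understand their symbols. Consider the Koszul resolution
$$\cdots\to\wedge^2\mathcal R\otimes S_{k-2}\to\mathcal R\otimes S_{k-1}\to M_k\to0 .$$
Its pieces $(\ )_{[0]}$ and $(\ )_{[1]}$ are the Koszul resolutions of $(M_k)_{[0]}$ and $S^{k-1}\mathcal Q$, and its other pieces are zero.

Tensoring with $W$ and taking the $d$-th symmetric power of the complex, we get a resolution $\mathcal F^d_\bullet\to S^dM$. It stays exact after applying any $(\ )_{[a]}$. The term $\mathcal F^d_l$ is a sum of bundles $\mathbb S_\mu\mathcal R$ with $|\mu|=d+l$, and $\mathcal F^d_0=S^d(\mathcal R\otimes S_{k-1}\otimes W)$.

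Let $\mathcal F^{d,a}_l\subset\mathcal F^d_l$ be the sum of the summands with $\mu_1\le a$. By 1.3(a), $\mathcal F_l^{d,a}(a)$ is the subsheaf of $\mathcal F^d_l(a)$ generated by global sections. Therefore $\mathcal F^{d,a}_\bullet$ is a subcomplex, and $\mathcal F_0^{d,a}\cdot\mathcal F_0^{d',a'}\subset\mathcal F_0^{d+d',a+a'}$.

Now fix $b$ with $0\le b\le k-1$, and put
$$\mathcal Z^d_l=(\mathcal F_l^{d,d-b})_{[d-b]}.$$
By (1.4.1), this is the $0$-th cohomology sheaf of $\mathcal C_{d-b}(\mathcal F^d_l)$.

Call a bundle $\mathcal A$ on $G$ *high* if it is a sum of bundles $\mathbb S_\alpha\mathcal Q$ with $\alpha_2\ge k+1$. Let $Y^i_d(\mathcal A)$ be the $i$-th cohomology of the complex of vector spaces $H^0(G,\mathcal A\otimes\mathcal C_{d-b}(S^dM))$. The $e$-th term of $\mathcal C_{d-b}(S^dM)$ is
$$S^{d-b+e}(S^{k-1}\mathcal Q\otimes W)\otimes S^{b-e}\big((M_k)_{[0]}\otimes W\big)\otimes\wedge^e\mathcal S. \tag{2.5.1}$$

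**Lemma 2.5.** *Let $\mathcal A$ be high.*

*a) If $i\ge1$ and $d>2(b-i)$, then $Y^i_d(\mathcal A)=0$.*

*b) If $d>2b$, the map $H^0(\mathcal A\otimes\mathcal Z^d_0)\to Y^0_d(\mathcal A)$ is onto.*

*c) If $d>2b+2$, its kernel is the image of $H^0(\mathcal A\otimes\mathcal Z^d_1)$.*

*Proof.* The bundle $(M_k)_{[0]}$ is resolved by sums of exterior powers of $\mathcal S$. So the tensor product of (2.5.1) with $\mathcal A$ is resolved by sums of bundles $\mathbb S_\alpha\mathcal Q\otimes\mathbb S_\gamma\mathcal S$ with $\gamma_1\le b<\alpha_2$. By 1.3(b) it has no higher cohomology.

Thus $Y^i_d(\mathcal A)$ is the hypercohomology of $\mathcal A\otimes\mathcal C_{d-b}(S^dM)$, or equally of the total complex of $\mathcal A\otimes\mathcal C_{d-b}(\mathcal F^d_\bullet)$. It is built from the groups
$$H^t\big(G,\mathcal A\otimes\mathcal H^e(\mathcal C_{d-b}(\mathcal F^d_l))\big),\qquad t+e-l=i. \tag{2.5.2}$$

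We claim that if $i\ge-1$ and $d>2(b-i)$, the group (2.5.2) vanishes unless $t=e=0$. Suppose that it is nonzero. By (1.4.1) there are partitions $\mu,\gamma$ with
$$H^t(\mathcal A\otimes\mathbb S_\gamma\mathcal S)\ne0,\qquad z:=\mu_{e+1}=d-b+e\ge0,\qquad b+l=|\gamma|\ge e(z+1).$$

If $t\ge1$, then 1.3(b) gives $s\ge t/2$ with $b+l\ge s(k+2+s)\ge s(b+4)$. Hence $l\ge4s\ge\max(4,2t)$. In particular $l\ge2t$ in all cases.

If $e=0$ and $t\ge1$, we get $i=t-l\le-l/2\le-2$, which is excluded.

If $e\ge1$, then $z\le ez\le b+l-e=b-i+t$. On the other hand
$$z=d-b+e>b-2i+e=b-i+l-t\ge b-i+t .$$
This contradiction proves the claim.

Part a) follows at once. The groups with $t=e=0$ form the complex $H^0(\mathcal A\otimes\mathcal Z^d_\bullet)$, which maps to the complex computing the hypercohomology. The cohomology of the cone of this map is built from the remaining groups (2.5.2). The claim for $i=0$ and $i=-1$ now gives b) and c). $\square$

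The last lemma is a pigeonhole argument for binary forms.

**Lemma 2.6.** *Let $1\le h\le k-b$ and $q=k+1+h+b$. If $\mathcal A$ is high, the multiplication map*
$$Y^0_{q-2h}(\mathcal A\otimes J_h(\mathcal Q))\to Y^0_q(\mathcal A)$$
*is onto.*

*Proof.* Let $E=\mathbf C^2$ and $T=\operatorname{Sym}(S^{k-1}E\otimes W)$, and let $J\subset T$ be the ideal generated by $J_h(E)$. We proceed in three steps.

**(2.6.1)** *A monomial ideal inside $J$.* Choose pairwise independent $x_1,\dots,x_k\in E$. The products $y_j=\prod_{i\ne j}x_i$ form a basis of $S^{k-1}E$. So $T=T_1\otimes\cdots\otimes T_k$, where $T_j=\operatorname{Sym}(y_j\otimes W)$. Let $\mathfrak n_j$ be the irrelevant ideal of $T_j$.

Define the *excess* of a monomial to be its degree minus the number of factors $T_j$ which it involves. The excess does not decrease under multiplication. Let $J_1$ be the ideal spanned by the monomials of excess at least $h$, and let $J_0$ be its part of degree at least $2h$.

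We have $J_0\subset J$. Indeed, a monomial of degree $2h$ in $J_0$ involves at most $h$ of the $y_j$. These have a common factor of degree $k-h$, so the monomial lies in $J_h(E)$. From a monomial of $J_0$ of larger degree one can remove a variable and stay in $J_0$. If the excess is greater than $h$, any variable will do. If it equals $h$, more than $h$ factors $T_j$ are involved, so one of them contributes a single variable, and we remove that one.

Every monomial of degree $k+1+h$ lies in $J_0$. Moreover,
$$\operatorname{Tor}^T_{i+1}(T/J_0,\mathbf C)\ \text{ lives in degrees }\le2h+2i\qquad(i\ge0). \tag{2.6.1.1}$$

To see this, note first that $J_1/J_0$ lives in degrees at most $2h-1$, so it satisfies the same bound. Next, filter $T/J_1$ by the excess. The quotients are sums of modules $\bigotimes_jP_j(c_j)$ with $\sum c_j\le h-1$, where
$$P_j(0)=T_j/\mathfrak n_j^2,\qquad P_j(c)=\mathfrak n_j^{c+1}/\mathfrak n_j^{c+2}\quad(c\ge1).$$
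The group $\operatorname{Tor}_i^{T_j}(P_j(c),\mathbf C)$ lives in degree $0$ if $c=i=0$, and in degree $c+i+1\le 2c+2i$ otherwise. The Künneth formula gives (2.6.1.1).

**(2.6.2)** *A complex of $T$-modules.* Let $\tau:\tilde G\to G$ be the principal $GL(E)$-bundle of isomorphisms $\mathcal Q\cong E$, and set
$$C=\bigoplus_dH^0\big(\tilde G,\tau^*\mathcal C_{d-b}(S^dM)\big).$$
The differential is a derivation which vanishes on $M_{[1]}=S^{k-1}\mathcal Q\otimes W$. So, by (2.5.1), $C$ is a $GL(E)$-equivariant complex of graded free $T$-modules, and $C^e$ is generated in degree $b-e$.

We have $\tau_*\mathcal O_{\tilde G}=\bigoplus\mathbb S_\alpha\mathcal Q\otimes(\mathbb S_\alpha E)^*$, the sum being over all pairs of integers $\alpha_1\ge\alpha_2$. Hence the multiplicity space of $(\mathbb S_\alpha E)^*$ in $H^i(C)_d$ is $Y^i_d(\mathbb S_\alpha\mathcal Q)$.

Call a rational representation of $GL(E)$ *low* if it contains only representations $(\mathbb S_\alpha E)^*$ with $\alpha_2\le k$. The tensor product of a low representation with a polynomial one is low. So the largest low subrepresentation of an equivariant $T$-module is a submodule.

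Put $Y=H^0(C)$ and $D=C/Y$. Let $D'\subset D$ be the largest low subcomplex, and let $\bar D=D/D'$. Then $H^0(\bar D)=0$. For $i\ge1$ the module $H^i(\bar D)$ lives in degrees at most $2(b-i)$, by Lemma 2.5 a).

The group $H^{-1}(\bar D\otimes^{\mathbf L}_TT/J_0)$ is built from the groups $\operatorname{Tor}^T_{i+1}(H^i(\bar D),T/J_0)$. By (2.6.1.1) these live in degrees at most $2b+2h$. Since $b+h\le k$, we have $2b+2h<q$. Therefore
$$H^{-1}(\bar D\otimes_T^{\mathbf L}T/J_0)_q=0. \tag{2.6.2.1}$$

**(2.6.3)** *Conclusion.* Since $(T/J_0)_{q-b}=0$, we have $(C^0/J_0C^0)_q=0$. So the connecting map $H^{-1}(D\otimes^{\mathbf L}T/J_0)_q\to(Y/J_0Y)_q$ is onto. It follows that the composite
$$H^{-1}(D\otimes^{\mathbf L}T/J_0)_q\to H^{-1}(D\otimes^{\mathbf L}T/J)_q\to(Y/JY)_q$$
is onto. The second arrow is equivariant.

By (2.6.2.1), the image of the first arrow goes to zero in $H^{-1}(\bar D\otimes^{\mathbf L}T/J)$. It therefore lies in the image of $H^{-1}(D'\otimes^{\mathbf L}T/J)$. This last representation is low, because $T/J$ has an equivariant free resolution by polynomial representations. We conclude that $(Y/JY)_q$, which is the cokernel of $J_h(E)\otimes Y_{q-2h}\to Y_q$, is low. Taking the multiplicity spaces of $(\mathbb S_\alpha E)^*$ with $\alpha_2\ge k+1$ gives the lemma. $\square$

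**(2.7)** *Proof of Proposition 2.2.* On $\mathbf P^1$, multiplication by any nonzero form is surjective on $H^1$, so we may indeed assume $n\ge2$. Take $\dim W=q$. Then $M_k^{\otimes q}$ is a direct summand of $S^qM$, and it suffices to prove that
$$I:=S_k\cdot H^1(S^qM)$$
is all of $H^1(S^qM(k))$.

Let $I_a$ be the image of $H^1(\mathcal F_0^{q,a}(k))$ in $H^1(S^qM(k))$. By Lemma 2.3 for $\mathcal E_0=\mathcal O$, the space $I_q$ is everything. By 1.3(a), $I_a=0$ for $a\le k+1$. So it is enough to show that
$$I_a\subset I+I_{a-1}\qquad\text{for } k+2\le a\le q .$$

Put
$$b=q-a,\qquad h=a-k-1,\qquad u=a-2h=k+1-h,\qquad\mathcal A=\mathbb S_{(a-1,\,k+1)}\mathcal Q .$$
Then $h\ge1$ and $b+h=q-k-1\le k$. Hence $b\le k-1$, $q-2h>2b$ and $q>2b+2$.

By 1.5, the symbol $H^1(\mathcal F_l^{q,a}(k))\to H^0(\mathcal A\otimes\mathcal Z_l^q)$ is onto, with kernel $H^1(\mathcal F_l^{q,a-1}(k))$. Consider the composite
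$$\bar\sigma:H^1(\mathcal F_0^{q,a}(k))\to H^0(\mathcal A\otimes\mathcal Z^q_0)\to Y^0_q(\mathcal A).$$
By Lemma 2.5 c), its kernel is the sum of $H^1(\mathcal F_0^{q,a-1}(k))$ and the image of $H^1(\mathcal F_1^{q,a}(k))$. So $\ker\bar\sigma$ maps into $I_{a-1}$.

Now consider the multiplication map
$$\Pi=J_h(U)\otimes H^1\big(S^{2h}\mathcal R(h-1)\big)\otimes H^0\big(\mathcal F_0^{q-2h,u}(u)\big)\longrightarrow H^1(\mathcal F^{q,a}_0(k)).$$
By Lemma 2.4, the image of $\Pi$ in $H^1(S^qM(k))$ lies in $I$. It remains to see that $\bar\sigma$ maps the image of $\Pi$ onto $Y^0_q(\mathcal A)$.

Symbols are compatible with products, so the map $\Pi\to Y^0_q(\mathcal A)$ factors as
$$\Pi\to H^0\big(\mathcal A\otimes J_h(\mathcal Q)\otimes\mathcal Z_0^{q-2h}\big)\to Y^0_{q-2h}(\mathcal A\otimes J_h(\mathcal Q))\to Y^0_q(\mathcal A).$$
By 1.5 and 1.3(b), the three factors of $\Pi$ generate, respectively, the bundles
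$$J_h(\mathcal Q),\qquad\mathbb S_{(2h-1,\,h)}\mathcal Q,\qquad(\det\mathcal Q)^u\otimes\mathcal Z_0^{q-2h}.$$
Their tensor product is $\mathcal A\otimes J_h(\mathcal Q)\otimes\mathcal Z_0^{q-2h}$. So the first arrow is onto by 1.3(c), applied to each summand $\mathbb S_\gamma\mathcal S$ of $\mathcal Z_0^{q-2h}$. The second arrow is onto by Lemma 2.5 b), and the third by Lemma 2.6. $\square$

**(2.8)** *Proof of Theorem 2.1.* By $(*)$, the bundle $\mathcal E_0=f_*L_0$ is $0$-regular. So $L_0$ is globally generated, and $L$ is ample and globally generated. Put $\mathcal E=f_*L=\mathcal E_0(k)$. Since $H^0(L)=H^0(\mathcal E)$, there is an exact sequence
$$0\to f^*M_{\mathcal E}\to M_L\to\mathcal N\otimes f^*\mathcal O(k)\to0 .$$

Let $1\le q\le2k+1$ and $t\ge1$. The bundle $f_*(\wedge^qM_L\otimes L^{\otimes t})$ has a filtration with quotients
$$\wedge^{q-b}M_{\mathcal E}\otimes f_*(\wedge^b\mathcal N\otimes L_0^{\otimes t})\otimes\mathcal O(k(b+t)),\qquad0\le b\le q,$$
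the one with $b=0$ being a subbundle. By $(*)$ and 1.1, such a quotient is $(q-k(b+t))$-regular. If $b+t\ge2$ it is therefore $1$-regular, and its $H^1$ vanishes.

This proves the vanishing required in 1.2 when $t\ge2$. When $t=1$ it shows that
$$H^1(\mathbf P,\wedge^qM_{\mathcal E}\otimes\mathcal E)\to H^1(X,\wedge^qM_L\otimes L) \tag{2.8.1}$$
is onto. We finish by showing that this map is zero.

By Lemma 2.3, $H^1(M_{\mathcal E}^{\otimes q}\otimes\mathcal E)$ is a quotient of $H^1(M_k^{\otimes q}(k))\otimes W_0^{\otimes q+1}$. Proposition 2.2 then shows that $H^0(\mathcal E)\otimes H^1(M_{\mathcal E}^{\otimes q})\to H^1(M_{\mathcal E}^{\otimes q}\otimes\mathcal E)$ is onto. So the source of (2.8.1) is spanned by products $v\xi$, with $v\in H^0(\mathcal E)=H^0(L)$ and $\xi\in H^1(\mathbf P,\wedge^qM_{\mathcal E})$.

Such a product maps to $v\xi'$, where $\xi'\in H^1(X,\wedge^qM_L)$ is the image of $f^*\xi$. The image of $\xi'$ in $\wedge^qH^0(L)\otimes H^1(\mathcal O_X)$ comes from $\wedge^qH^0(L)\otimes H^1(\mathcal O_{\mathbf P})=0$. Hence $v\xi'=0$ by 1.2. $\square$

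## 3. Adjoint line bundles

We now apply Theorem 2.1 to a linear projection of an embedded variety.

**Theorem 3.1.** *Let $X$ be a smooth projective variety of dimension $n\ge1$, let $A$ be very ample, let $B$ be nef, and let $p\ge1$. If $m\ge n+1+p/2$, then $K_X\otimes A^{\otimes m}\otimes B$ satisfies $N_p$.*

Put $L_0=K_X\otimes A^{\otimes n+1}\otimes B$. By Kodaira vanishing it is $0$-regular with respect to $A$, so it is globally generated. To check $(*)$ we use the next lemma. Both the lemma and its method come from Ein and Lazarsfeld [EL], §2, and we include a proof for completeness.

**Lemma 3.2.** *For $b\ge0$ and $t,i\ge1$, one has $H^i(M_{L_0}^{\otimes b}\otimes L_0^{\otimes t}\otimes A^{\otimes b-i})=0$.*

*Proof.* Embed $X$ by $|A|$, with normal bundle $N$ of rank $c$. The bundle $\mathcal V=N\otimes A^{-1}$ is globally generated, and $\det\mathcal V=K_X\otimes A^{\otimes n+1}$.

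Restricting to $X$ the linear resolution of $L_0$ on the ambient space, we get a complex
$$\cdots\to F_2\to F_1\to M_{L_0}\to0,$$
where $F_j$ is a sum of copies of $A^{-j}$. It is exact at $M_{L_0}$, and its homology at $F_j$ is
$$L_0\otimes\wedge^jN^*=\wedge^{c-j}\mathcal V\otimes A^{-j}\otimes B .$$
So, for a vector bundle $\mathcal G$, the group $H^i(M_{L_0}\otimes\mathcal G)$ vanishes as soon as
$$H^{i+j-1}(A^{-j}\otimes\mathcal G)=H^{i+j}(\wedge^{c-j}\mathcal V\otimes A^{-j}\otimes B\otimes\mathcal G)=0\qquad\text{for all }j\ge1.$$

Applying this $b$ times, we are reduced to the vanishing of groups
$$H^{i'}\big(K_X\otimes A^{\otimes n+1-i'+s}\otimes B'\otimes\wedge^{c-j_1}\mathcal V\otimes\cdots\otimes\wedge^{c-j_s}\mathcal V\big),$$
where $s\ge0$, $B'$ is nef and $i'\ge i+j_1+\dots+j_s$. We may assume $i'\le n$, and then $A'=A^{\otimes n+1-i'+s}\otimes B'$ is ample.

The Le Potier–Sommese vanishing theorem ([EL], §1; [L], §7.3) states that $H^{i'}(K_X\otimes A'\otimes\wedge^a\mathcal W)=0$ for $i'>\operatorname{rank}\mathcal W-a$, if $\mathcal W$ is globally generated and $A'$ is ample. We apply it to $\mathcal W=\mathcal V^{\oplus s}$ and $a=sc-\sum j_\nu$. $\square$

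**(3.3)** *Proof of Theorem 3.1.* Let $f:X\to\mathbf P$ be given by $n+1$ sections of $A$ without common zeros. It is finite and flat. We prove $(*)$ by induction on $b$.

By Lemma 3.2, $f_*(M_{L_0}^{\otimes b}\otimes L_0^{\otimes t})$ is $b$-regular. This includes the case $b=0$ of $(*)$. With $\mathcal E_0=f_*L_0$ we have an exact sequence
$$0\to f^*M_{\mathcal E_0}\to M_{L_0}\to\mathcal N\to0 .$$
So the kernel of the surjection $f_*(M_{L_0}^{\otimes b}\otimes L_0^{\otimes t})\to f_*(\mathcal N^{\otimes b}\otimes L_0^{\otimes t})$ is filtered by bundles
$$M_{\mathcal E_0}^{\otimes j}\otimes f_*(\mathcal N^{\otimes b-j}\otimes L_0^{\otimes t}),\qquad j\ge1 .$$
These are $b$-regular, by 1.1 and the induction hypothesis. Hence the quotient is $b$-regular too.

Now apply Theorem 2.1 with $k=m-n-1\ge p/2$. $\square$

## 4. Powers of a base-point-free line bundle

When $L_0$ is pulled back from $\mathbf P$, condition $(*)$ follows from the splitting of $f_*\mathcal O_X$ by the trace. Neither smoothness nor very ampleness is then needed.

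**Theorem 4.1.** *Let $X$ be a Cohen–Macaulay projective variety of dimension $n\ge1$, and let $A$ be ample and base-point-free. Assume that $H^i(A^{\otimes r-i})=0$ for all $i\ge1$. If $p\ge1$ and $l\ge r+p/2$, then $A^{\otimes l}$ satisfies $N_p$.*

*Proof.* Let $f:X\to\mathbf P$ be given by $n+1$ sections of $A$ without common zeros. It is finite, and it is flat because $X$ is Cohen–Macaulay. Write $f_*\mathcal O_X=\mathcal O\oplus\mathcal T$, where $\mathcal T$ is the trace-zero module, and put $L_0=A^{\otimes r}$.

By hypothesis $f_*L_0=\mathcal O(r)\oplus\mathcal T(r)$ is $0$-regular. In particular $r\ge0$. The map $f^*f_*L_0\to L_0$ is an isomorphism on the summand $f^*\mathcal O(r)$, so $\mathcal N\cong f^*\mathcal T(r)$. Therefore
$$f_*(\mathcal N^{\otimes b}\otimes L_0^{\otimes t})\cong\mathcal T(r)^{\otimes b}\otimes f_*L_0\otimes\mathcal O((t-1)r),$$
which is $0$-regular by 1.1. Theorem 2.1 applies with $k=l-r$. $\square$

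**Corollary 4.2.** *Let $p\ge1$, and let $X$ be a projective variety of dimension $n\ge 1$.*

*1) If $X$ is smooth, $K_X$ is numerically trivial and $A$ is ample and base-point-free, then $A^{\otimes l}$ satisfies $N_p$ for $l\ge n+1+p/2$.*

*2) If $X$ is smooth and $K_X$ is ample and base-point-free, then $K_X^{\otimes l}$ satisfies $N_p$ for $l\ge n+2+p/2$.*

*3) If $X$ is a normal toric variety and $A$ is ample, then $A^{\otimes l}$ satisfies $N_p$ for $l\ge n+p/2$.*

*Proof.* By Kodaira vanishing we may take $r=n+1$ in 1) and $r=n+2$ in 2). A normal toric variety is Cohen–Macaulay, and its nef line bundles are base-point-free and have no higher cohomology. So we may take $r=n$ in 3). $\square$

**Remark 4.3.** The conclusion of Theorem 3.1 holds for any ample, base-point-free $A$ for which $L_0=K_X\otimes A^{\otimes n+1}\otimes B$ satisfies $(*)$. We have verified $(*)$ when $A$ is very ample, and when $K_X\otimes B$ is a power of $A$. We do not prove it in general.

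## 5. Examples

We end by showing how far the bounds could be improved.

**Example 5.1.** *For every $n\ge1$, every $r\ge2$ and every even $p\ge2$, there is a smooth pair $(X,A)$ as in Theorem 4.1 such that $A^{\otimes r+p/2-1}$ does not satisfy $N_p$.*

Let $f:X\to\mathbf P^n$ be the double cover branched along a smooth hypersurface of degree $2r$, and let $A=f^*\mathcal O(1)$. Then $f_*\mathcal O_X=\mathcal O\oplus\mathcal O(-r)$, which is $r$-regular. Write $p=2k+2$ and $L=A^{\otimes r+k}$. The bundle $L$ is very ample, and
$$H^0(L)=H^0(\mathcal O(r+k))\oplus H^0(\mathcal O(k)).$$

Choose $k+2$ collinear points outside the branch locus, and let $Z$ be their preimage. The two summands of $H^0(L)$ restrict to $Z$ with ranks $k+2$ and $k+1$. So the $p+2$ points of $Z$ span a linear space of dimension $p$ in the embedding given by $L$. This space meets $X$ only in $Z$, because the $k+2$ points are cut out by forms of degree $r+k\ge k+2$.

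By [EGHP], Theorem 1.1, property $N_p$ implies that a finite intersection of $X$ with a linear space of dimension $p$ has length at most $p+1$. Hence $L$ does not satisfy $N_p$. $\square$

Here $K_X=A^{\otimes r-n-1}$. Taking $r=n+1$ and $r=n+2$, we see that parts 1) and 2) of Corollary 4.2 are also sharp for every even $p$. For odd $p\ge3$, the same examples show that the least admissible $l$ can be lowered by at most one.

**Example 5.2.** *For $n\ge2$, the bound of Theorem 3.1 is sharp when $p=7$ or $8$, and the coefficient $1/2$ cannot be replaced by a number smaller than $1/3$.*

Take $X=\mathbf P^n$, $A=\mathcal O(1)$ and $B$ trivial, so that the adjoint bundle is $\mathcal O(m-n-1)$. Ottaviani and Paoletti [OP] proved that $\mathcal O(d)$ does not satisfy $N_{3d-2}$ when $d\ge3$. The case $d=3$ gives the first assertion, and letting $d$ grow gives the second. $\square$

## References

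[BL] P. Bangere and J. Lacini, *Syzygies of adjoint linear series on projective varieties*, Duke Math. J. **174** (2025), 473–499.

[Bo] R. Bott, *Homogeneous vector bundles*, Ann. of Math. (2) **66** (1957), 203–248.

[BCR] W. Bruns, A. Conca and T. Römer, *Koszul homology and syzygies of Veronese subalgebras*, Math. Ann. **351** (2011), 761–779.

[CP] F. Caucci and J. Park, *Counterexamples to Mukai's conjecture on syzygies of algebraic varieties*, arXiv:2612.39869.

[EL] L. Ein and R. Lazarsfeld, *Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension*, Invent. Math. **111** (1993), 51–67.

[EGHP] D. Eisenbud, M. Green, K. Hulek and S. Popescu, *Restricting linear syzygies: algebra and geometry*, Compos. Math. **141** (2005), 1460–1478.

[GP1] F. J. Gallego and B. P. Purnaprajna, *Projective normality and syzygies of algebraic surfaces*, J. Reine Angew. Math. **506** (1999), 145–180.

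[GP2] F. J. Gallego and B. P. Purnaprajna, *On the canonical ring of covers of surfaces of minimal degree*, arXiv preprint (2001).

[G] M. Green, *Koszul cohomology and the geometry of projective varieties*, J. Differential Geom. **19** (1984), 125–171.

[HSS] M. Hering, H. Schenck and G. G. Smith, *Syzygies, multigraded regularity and toric varieties*, Compos. Math. **142** (2006), 1499–1506.

[K] B. Kostant, *Lie algebra cohomology and the generalized Borel–Weil theorem*, Ann. of Math. (2) **74** (1961), 329–387.

[L] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, Berlin, 2004.

[OSS] C. Okonek, M. Schneider and H. Spindler, *Vector Bundles on Complex Projective Spaces*, Birkhäuser, Boston, 1980.

[OP] G. Ottaviani and R. Paoletti, *Syzygies of Veronese embeddings*, Compositio Math. **125** (2001), 31–37.
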